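# One force, one solution for all velocities at once: the Burgers equation with Poisson forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bakhtin, Cator and Khanin proved that, for each fixed mean velocity, the Burgers equation with Poisson forcing almost surely has a unique, attracting global solution. We determine what happens for all velocities in a single realization of the forcing. On compact sets the solution is a step function of the mean velocity. Uniqueness, attraction and coalescence of minimizers hold simultaneously outside a random countable dense set of velocities. At every velocity in that set, uniqueness fails. This proves the "jump condition" for the Busemann process of a model with no known exact solution. We also obtain a polynomial rate of convergence to equilibrium.

## 1. Introduction

### 1.1. The model

Let $\omega$ be a Poisson process of unit intensity on $\mathbb R^2=\{(x,t)\}$. The *action* of a path $\gamma:[t_0,t_1]\to\mathbb R$ is $\frac12\int\dot\gamma^2$ minus the number of points of $\omega$ that it visits during $[t_0,t_1)$. Let $A(p,q)$ be the least action from $p$ to $q$. Minimizing paths are *geodesics*. A *ray* is a forward or backward semi-infinite geodesic, and its *slope* is $\lim\gamma(t)/t$.

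Let $\mathbb H$ be the space of locally Lipschitz functions $W$ with $W(x)\ge -C(1+|x|)$ for some $C$. The Burgers dynamics on potentials is
$$\Phi^{t_0,t}W(x)=\min_y\{W(y)+A((y,t_0),(x,t))\}.$$
A *global solution* is a function $U$ on $\mathbb R^2$ with $U(\cdot,t)\in\mathbb H$ and $\Phi^{t_0,t}U(\cdot,t_0)=U(\cdot,t)$ for all $t_0<t$. Its velocity field is $u=\partial_xU$. It has *mean velocity* $v$ if $U(x,t)/x\to v$ as $x\to\pm\infty$, for every $t$.

The basin $\mathbb B_v\subset\mathbb H$ of [BCK] is defined as follows.

- For $v=0$: $\liminf_{|x|\to\infty}W(x)/|x|\ge0$.
- For $v>0$: $\lim_{x\to-\infty}W(x)/x=v$ and $\liminf_{x\to+\infty}W(x)/x>-v$.
- For $v<0$: $W(-\,\cdot)\in\mathbb B_{-v}$.

### 1.2. Previous results

The main theorem of Bakhtin, Cator and Khanin [BCK] concerns a **fixed** $v$. Almost surely there is a unique stationary global solution $U_v$ with mean velocity $v$, it attracts $\mathbb B_v$, and all rays of slope $v$ coalesce. The null set depends on $v$, and no rate is obtained. For other forcings and for positive viscosity, see [B, BL, DGR, Li].

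The picture for all velocities at once is known for exactly solvable models: the exponential corner growth model [FS, JRS1] and the directed landscape [BuSS, BBS]. Exceptional velocities are also known to exist for the KPZ equation [GRSS]. These proofs use explicit joint laws of Busemann functions.

For non-solvable lattice models, 2026 brought proofs of the absence of bigeodesics [O], differentiability of the shape [JRS2], and the absence of three geodesics from one point in one direction [JRS3]. The remaining input for the full description in [JRS1] is the *jump condition*: the Busemann function changes with the direction only by isolated jumps. In December 2026, [JRS3, §1.3] states that it "remains open in non-solvable settings".

### 1.3. New results

**Theorem 1.** Almost surely there are a countable dense set $\Xi\subset\mathbb R$ and, for every $v\in\mathbb R$, global solutions $U_{v-},U_{v+}$ with mean velocity $v$, vanishing at the origin, such that the following hold.

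1. *(Jump condition.)* For each compact $Q\subset\mathbb R^2$, the map $v\mapsto U_{v+}|_Q$ is a right-continuous step function with finitely many jumps in each bounded interval. Its left limits are $U_{v-}|_Q$.
2. For every $v\notin\Xi$, the function $U_v:=U_{v-}=U_{v+}$ is the only global solution with mean velocity $v$, up to a constant. All backward rays of slope $v$ coalesce. For every $W\in\mathbb B_v$ and compact $Q$, the difference $\Phi^{t_0,t}W(x)-U_v(x,t)$ is constant on $Q$ for all sufficiently negative $t_0$.
3. For every $v\in\Xi$, the velocity fields of $U_{v-}$ and $U_{v+}$ differ, and there are backward rays of slope $v$ that do not coalesce.

Moreover, $\mathbb P(v\in\Xi)=0$ for each fixed $v$.

Part 2 is a pathwise statement: the competing solution need not be stationary.

**Theorem 2.** There are absolute constants $c,C_0>0$ such that the following hold.

1. For $v\in\mathbb R$ and $0<\varepsilon\le1$,
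$$c\varepsilon\le\mathbb P\big(u_v(\cdot,0)\ne u_{v+\varepsilon}(\cdot,0)\text{ in }L^1[0,1]\big)\le C_0\varepsilon .$$
2. Let $v\in\mathbb R$, $\beta>0$, $r\ge1$ and $T\ge2$. With probability at least $1-C(v,\beta)\,r\,T^{-1/4}(\log T)^{C_0}$, every $W\in\mathbb H$ with $|W(x)-vx|\le\beta(1+\sqrt{|x|})$ satisfies
$$\partial_x\Phi^{-T,0}W=u_v(\cdot,0)\quad\text{a.e. on }[-r,r].$$

The second part gives a rate of convergence in total variation on bounded windows. We do not claim that the exponent $1/4$ is optimal. The proofs use shear invariance, so they do not settle the jump condition for general lattice weights.

**Method.** We count the distinct points at which rays from the two ends of an interval merge, as their common slope varies. Section 3 finds scales at which only polylogarithmically many nearly parallel rays can be disjoint. Section 4 excludes long chains of near-ties. Section 5 deduces that an interval of length $r$ has at most $r^{1-c}$ merging points up to any polynomial time. A recursion over scales then removes the time restriction.

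Several tools are borrowed. Record scales and the comparison of random and non-random fluctuations follow ideas of [BaSS] and [ADH]. Applying the Harris inequality conditionally on a geodesic comes from [DEP]. Bounding the number of disjoint geodesics through thin tubes appears in [BHS]. Anti-concentration by a small change of measure is in the spirit of [C].

## 2. Preliminaries

Until Section 6, rays run forward in time. A path is *$g$-optimal* if its action exceeds the minimum for its endpoints by at most $g$. Subpaths inherit this property.

### 2.1. Inputs

We use the following facts from [BCK], together with their time reversals.

**(I1)** Geodesics, and minimizers for $\Phi$, exist and are broken lines with vertices in $\omega$. The law of $\omega$ is invariant under translations, reflections and shears $(x,t)\mapsto(x+ut,t)$. Let $\alpha<0$ be the time constant. For $q-p=(x,\tau)$, put
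$$\bar A(p,q)=A(p,q)-\alpha\tau-\frac{x^2}{2\tau}.$$
This is unchanged when $p,q,\omega$ are sheared together. With $\bar A_t=\bar A((0,0),(0,t))$, we have $\kappa(t):=\mathbb E\bar A_t\ge0$. (Sections 2 and 4.)

**(I2)** For $m\ge1$ and $t>0$, $\|\bar A_t\|_{L^m}\le Cm\sqrt{t+2}\,\log^2(t+2)$. (Integrate the tail bounds of Theorem 5.1 and Lemma 8.2. For small $t$, use monotonicity of the action in $t$.)

**(I3)** Almost surely every ray has a slope in $[-\infty,\infty]$. For fixed $v$, almost surely rays of slope $v$ start from every point and all coalesce, and the one from a given point is unique. (Section 6.)

**(I4)** With probability at least $1-Ce^{-n^c}$, every ray from the origin with slope $|v|\le2$ satisfies $|\gamma(t)/t-v|\le Ct^{-1/5}$ for $t>n$. (Corollary 6.6.)

We also use the Mecke formula and the Harris inequality for Poisson processes [LP]. Rosenthal's inequality [JSZ] is used in the following form: for i.i.d. $Z_i\ge0$ and $p\ge2$,
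$$\|Z_1+\dots+Z_m\|_{L^p}\le Cp\,\big(m\,\mathbb EZ_1+m^{1/p}\|Z_1\|_{L^p}\big).$$

Suppose that $p',p,q,q'$ are in time order, with time gaps at least $h$, and lie within horizontal distance $d$ of one line. Shearing that line to the vertical and concatenating paths gives
$$\bar A(p',q')\le\bar A(p',p)+\bar A(p,q)+\bar A(q,q')+6d^2/h.\tag{2.1}$$

### 2.2. Merging points

Almost surely, geodesics between points of $\omega\cup\mathbb Z^2$ are unique. Indeed, the action of a broken line is strictly convex in the position of each vertex, so ties have probability zero. Geodesics are straight away from $\omega$, so at interior times they can split or merge only at points of $\omega$. This gives the following property.

**(M)** The set of times at which two geodesics meet is an interval, provided any endpoint they share lies in $\omega\cup\mathbb Z^2$.

Let $I$ be a horizontal segment with endpoints $o,o'\in\mathbb Z^2$, with $o$ on the left. For rational $v$, let $L_v$ and $R_v$ be the rays of slope $v$ from $o$ and $o'$. Their first common point is the *merging point* $z_v=z_v(I)$. Put
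$$\Delta(v)=\Delta_I(v)=A(o,z_v)-A(o',z_v).$$

**Lemma 2.1.** Let $v<v'$ be rational.

1. $L_v\le\min(L_{v'},R_v)\le\max(L_{v'},R_v)\le R_{v'}$.
2. $g:=\Delta(v')-\Delta(v)$ is nonnegative. The paths $\min(L_{v'},R_v)$ and $\max(L_{v'},R_v)$ are $g$-optimal, and each consists of two pieces of rays.
3. The following are equivalent: $z_v=z_{v'}$; $L_v$ meets $R_{v'}$; $\Delta(v)=\Delta(v')$.

*Proof.* Part 1 follows from (M).

Let $p$ be the first common point of $L_{v'}$ and $R_v$. By (M), the minimum follows $L_{v'}$ up to $p$ and $R_v$ afterwards, and the maximum does the opposite. Put $\delta=A(o,p)-A(o',p)$. Up to any distant endpoint, their excess actions are $\delta-\Delta(v)$ and $\Delta(v')-\delta$. Both are nonnegative, which proves part 2.

If $L_v$ meets $R_{v'}$, then all four rays pass through that point, and (M) gives $z_v=z_{v'}$. This implies $g=0$. If $g=0$, uniqueness shows that the minimum is $L_v$ and the maximum is $R_{v'}$, so these meet at $p$. ∎

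The core of the paper is the following result.

**Theorem 3.** Let $I=[0,1]\times\{0\}$ and $\mathcal Z(I)=\{z_v(I):v\in\mathbb Q\cap[0,1]\}$. Then $\mathbb E|\mathcal Z(I)|<\infty$. The probability that $\mathcal Z(I)$ contains a point later than time $T$ is at most $CT^{-c}$.

### 2.3. Uniform estimates

Let $N$ be large, let $\ell=\log N$, and write $\|\cdot\|$ for the $L^{\ell^2}$ norm. We use these conventions.

- $\Lambda$ denotes a power of $\ell$ with an absolute exponent, which may change from line to line.
- A quantity is *negligible* if it is $O(N^{-a})$ for every $a$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.
- A parameter is *polynomially large* if it is at least $N^\theta$ for a fixed $\theta>0$. Negligible terms, and the meaning of "$N$ large", may depend on $\theta$.

Let $\mathcal B=[-N^{20},N^{20}]^2$. Call a configuration *sparse* if each square $z+[0,1)^2$, $z\in\mathbb Z^2$, contains at most $\log^4(N+|z|)$ points. A Poisson process of intensity at most $2$ is sparse with probability at least $1-e^{-\ell^4}$.

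**Lemma 2.2.** In a sparse configuration, let a path with endpoints in $[-N^{11},N^{11}]^2$ have displacement $(x,\tau)$ and action at most $x^2/2\tau+g$, where $0\le g\le N$. Put $D=1+\tau+|x|+g$. Then the path collects at most $\Lambda D$ points and stays within $\Lambda\sqrt{\tau D}$ of its chord. In particular, it stays in $\mathcal B$.

*Proof.* If the path $\pi$ collects $n$ points, then $E:=\frac12\int(\dot\pi-x/\tau)^2\le n+g$. Its length is $\mathcal L\le\tau+|x|+\sqrt{2\tau E}$, and sparseness gives $n\le C(1+\mathcal L)\log^4(N^{12}+\mathcal L)$. These inequalities imply $n\le\Lambda D$. The distance from the chord is at most $\sqrt{2\tau E}$. ∎

Define
$$\sigma(t)=1+\sup_{u\le t}\|\bar A_u\|,\qquad S(t)=\sup\{|\bar A(p,q)|:\ p,q\in\mathcal B,\ \text{time gap in }[1,t]\}.$$
Apply (2.1) with $d=h=1$, moving the endpoints outward or inward to lattice points, and use $\bar A\le|\alpha|\tau$ on the short pieces. This bounds $S(t)$ by a constant plus a maximum of $|\bar A|$ over $N^C$ lattice pairs with time gap at most $t+4$. Since $N^{C/\ell^2}\to1$, this and Markov's inequality give
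$$\|S(t)\|\le C\sigma(t+4),\qquad\text{and w.o.p. }\ S(t)\le C\sigma(t+5)\ \text{ for all }t\ge1.\tag{2.2}$$
By (I2), w.o.p.
$$S(t)\le\Lambda\sqrt t\quad\text{for all }t\ge1.\tag{2.3}$$
Since $\alpha<0$, on this event every geodesic in $\mathcal B$ visits a point of $\omega$ in every time interval of length $\Lambda$.

Let $\mathcal R$ be the family of rays with rational slopes in $[0,1]$ that start at $(i,0)$, with $i\in\mathbb Z$ and $|i|\le N$.

**Lemma 2.3 (straightness).** Let $\omega$ be sparse, let $\tau\le N$ be polynomially large, and let $1\le F\le N$ satisfy $S(y)\le F\cdot(y/\tau)^{3/4}$ for all $y\ge\tau$. Let $\pi$ be $F$-optimal, with endpoints in $[-N^{11},N^{11}]^2$, duration at least $\tau$, and chord slope $|u|\le3$. Then
$$|\pi(t')-\pi(t)-u(t'-t)|\le C\sqrt{\tau F}\qquad\text{whenever }|t'-t|\le\tau.$$

*Proof.* On a time interval of length $y\ge2$, let $\delta$ be the distance of the midpoint of $\pi$ from the chord. Near-optimality gives $2\delta^2/y\le F+3S(y)$.

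Bisect the time interval repeatedly. Down to lengths in $[\tau,2\tau)$, the changes in chord slope sum to at most $C\sqrt{F/\tau}$. From there down to lengths in $[1,2)$, the midpoint displacements sum to at most $C\sqrt{\tau F}$. On the last intervals, apply Lemma 2.2. ∎

By (I4) at time $N^{10}$, w.o.p. the lemma also applies to all rays in $\mathcal R$ on $[0,N^{10}]$, with $u$ the slope of the ray. By (2.3), w.o.p. we may always take $F=\Lambda\sqrt\tau$. This gives the deviation bound $\Lambda\tau^{3/4}$.

## 3. Disjoint rays separate

### 3.1. Regular scales

Put $\psi(x)=\max(x^{1/20},x^{3/4})$, so that $\psi(xy)\le\psi(x)\psi(y)$.

**Lemma 3.1.** For each polynomially large integer $n\le N^{1/4}$, there is $s\in[n^{1/8},n^3]$ with the following properties. Writing $\sigma=\sigma(s)$, we have $s^{1/20}\le\sigma\le\Lambda\sqrt s$ and
$$\sigma(t+5)\le C\sigma\,\psi(t/s)\qquad(t\ge1).\tag{3.1}$$

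*Proof.* We first show $\sigma(n)\ge cn^{1/9}$. Put $t=n/2$, $\eta=t^{-8/9}$ and $t'=(1+\eta)^{2/3}t$. The scaling $(x,t)\mapsto(\lambda x,\lambda^2t)$ preserves kinetic action. Hence the action from $(0,0)$ to $(0,t)$ at intensity $1+\eta$ has the law of $\bar A_{t'}+\alpha t'$.

At both intensities, the geodesic w.o.p. stays in a rectangle of area $\Lambda t^{7/4}$. Since $\eta^2\Lambda t^{7/4}\to0$, the two Poisson processes on this rectangle are at total variation distance $o(1)$. So $\bar A_t+\alpha t$ and $\bar A_{t'}+\alpha t'$ can be coupled to agree with probability $1-o(1)$. Markov's inequality gives $|\alpha|(t'-t)\le C\sigma(n)$, as claimed.

Let $s$ maximize $\sigma(t)/\psi(t/n)$ over integers $t\ge1$. A maximizer exists by (I2). For all such $t$,
$$\sigma(t)\le\sigma\,\psi(t/n)/\psi(s/n)\le\sigma\,\psi(t/s).$$
This gives (3.1), and the case $t=1$ gives $\sigma\ge s^{1/20}$. Finally,
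$$C\ell^2\sqrt s\,\log^2(s+2)\ge\sigma\ge cn^{1/9}\psi(s/n),$$
which forces $n^{11/81-o(1)}\le s\le n^{23/9+o(1)}$. ∎

Fix such an $s$, and put $w=\sqrt{s\sigma}$. For a constant $\nu>0$, (2.2) and (3.1) give
$$\mathbb ES(h)+d^2/h\le C\sigma\ell^{-\nu}\qquad\text{when } h=s\ell^{-20\nu},\ d=w\ell^{-11\nu}.\tag{3.2}$$

**Lemma 3.2.** There are $b\in[s/\Lambda,\Lambda s]$ and $d\in[w/\Lambda,w]$ such that
$$Y:=\inf_{|x|,|y|\le d}\bar A((x,0),(y,b))\quad\text{satisfies}\quad\mathbb EY\ge\sigma/\Lambda.$$

*Proof.* **Step 1: from a high moment to a first moment.** Choose $t\le s$ with $\|\bar A_t\|\ge\sigma/2$. By (3.1), $t\ge cs$. Put $m=\lceil\ell^{100}\rceil$, $u=t/m$, and
$$Z_i=\sup_{|x|,|y|\le N^{20}}\Big(\big|\bar A((x,(i-1)u),(y,iu))\big|-\frac{x^2+y^2}{ms}\Big)_+ ,\qquad 1\le i\le m.$$
The $Z_i$ are i.i.d., and $\|Z_i\|\le\|S(u)\|\le C\sigma\ell^{-5}$.

Subadditivity gives $\bar A_t\le\sum Z_i$. If the geodesic has positions $x_i$ at the times $iu$, then
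$$\sum_i\frac{(x_i-x_{i-1})^2}{2u}\ge\frac{2\max_i x_i^2}{t}\ge\sum_i\frac{x_{i-1}^2+x_i^2}{ms}.$$
So $\bar A_t\ge-\sum Z_i$ when $\omega$ is sparse. By (I2) and Cauchy–Schwarz, the non-sparse event contributes $o(1)$ to $\|\bar A_t\|$. Rosenthal's inequality now gives
$$\sigma/3\le C\ell^2\big(m\,\mathbb EZ_1+\sigma\ell^{-5}\big),$$
and therefore $\mathbb EZ_1\ge\sigma/\Lambda$.

**Step 2: fixing the endpoints.** W.o.p. $S(u)\le\sigma$, and then only $|x|,|y|\le\sqrt m\,w$ contribute to $Z_1$. Take $h,d$ from (3.2). By (2.1), we can move these endpoints outward or inward by time $h$ onto the grid $d\mathbb Z$. Thus w.o.p.
$$Z_1\le\max|\bar A(p,q)|+2S(h)+6d^2/h,$$
where the maximum is over $\ell^{C(\nu)}$ deterministic pairs with time gap $u\pm2h$. Fix $\nu$ large enough that the last two terms have mean at most $\mathbb EZ_1/2$. Then $\mathbb E|\bar A_{u'}|\ge\sigma/\Lambda$ for one of $u'=u\pm2h$.

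**Step 3: fluctuations force a large mean.** Let $X=\bar A_{u'}$, and let $X'$ be the same quantity with both endpoints translated by $Cw$. For $C$ large, Lemma 2.3 with $\tau=u'$ and $F$ of order $\sigma$ confines the two geodesics w.o.p. to disjoint strips. Restricting to these strips shows that $X,X'$ are within $o(1)$ in $L^1$ of an i.i.d. pair. Hence
$$\mathbb E|X-X'|\ge\mathbb E|X|-\kappa(u')-o(1).$$

Join $(0,-H)$ to $(0,u'+H)$ through the better of the two middle pieces. The choice is independent of the outer time strips, so
$$0\le\kappa(u'+2H)\le2\kappa(H)+\frac{C^2w^2}{H}+\kappa(u')-\frac12\mathbb E|X-X'|.$$
Take $H=\Lambda s$ with a large enough exponent. Then $\kappa(b_0)\ge\sigma/\Lambda$ for some $b_0\in\{u',H\}$.

**Step 4.** Choose new $h,d$ in (3.2), with $\nu$ large, and put $b=b_0-2h$. By (2.1),
$$\mathbb EY\ge\kappa(b_0)-2\mathbb ES(h)-6d^2/h\ge\kappa(b_0)/2.\qquad∎$$

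### 3.2. Separation

Keep $b$ and $d$ from Lemma 3.2. Note that $\sqrt s\le d\le\Lambda s^{3/4}$.

**Lemma 3.3.** There is an integer $M\le\Lambda$ such that, with $s_0=\lceil(M+2)b\rceil$, the following holds w.o.p. For each integer $t\in[0,2N]$, any two rays of $\mathcal R$ that are disjoint on $(t,t+s_0)$ are more than $d$ apart at one of the times $t+ib$, $1\le i\le M+1$.

*Proof.* Fix $t$ and a deterministic path $\zeta$. For $1\le i\le M$, let $Y_i$ be the infimum of $\bar A$ between points within $d$ of $\zeta$ at the times $t+ib$ and $t+(i+1)b$. By shear invariance, the $Y_i$ are independent copies of $Y$.

W.o.p. $|Y|\le\Lambda\sigma$ and
$$S(Mb)\le\sigma^*:=C\sigma\psi(Mb/s)\le\Lambda\sigma M^{3/4}.$$
Take $M$ to be a sufficiently large power of $\ell$, rounded to an integer. By Lemma 3.2, truncation and Hoeffding's inequality, the event
$$E_\zeta=\Big\{\sum_{i=1}^MY_i\le\sigma^*\Big\}$$
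has negligible probability, uniformly in $\zeta$. This event is increasing in $\omega$.

Suppose that $\gamma,\gamma'$ violate the conclusion at $t$. Let $\zeta$ be the part of $\gamma$ between a Poisson point in $(t,t+b)$ and one in $(t+(M+1)b,t+(M+2)b)$. Identify $\zeta$ with its sequence of Poisson points. The ray $\gamma'$ uses none of these points. By convexity of the kinetic term, the sum of $\bar A$ over its $M$ pieces is at most $S(Mb)$. Hence $\omega\setminus\zeta\in E_\zeta$.

For a fixed sequence $\zeta$, the event that it forms a geodesic in $\omega\cup\zeta$ is, up to a null set, decreasing in $\omega$. By the Mecke formula and the Harris inequality, the expected number of geodesic sequences $\zeta\subset\omega\cap\mathcal B$ with $\omega\setminus\zeta\in E_\zeta$ is at most
$$\sup_\zeta\mathbb P(E_\zeta)\cdot\mathbb E\#\{\text{geodesic sequences in }\omega\cap\mathcal B\}.$$
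By uniqueness of geodesics, the second factor is at most $\mathbb E|\omega\cap\mathcal B|^2\le N^C$. So the product is negligible. Now sum over $t$. ∎

**Corollary 3.4.** W.o.p. the following holds for all $t\in[0,N]$. Suppose that $J$ rays of $\mathcal R$ have slopes in an interval of length $s^{-1/2}$, lie within $\sqrt s$ of each other at time $t$, and are pairwise disjoint on $[t+4s_0,t+6s_0]$. Then $J\le\Lambda$.

*Proof.* By Lemma 2.3 with $\tau=s$ and $F=C\sigma$, the rays stay within $\Lambda w$ of each other on $[t,t+6s_0]$. By Lemma 3.3, each consecutive pair is more than $d$ apart at one of $M+1$ common times. Hence $(J-1)d\le(M+1)\Lambda w$. ∎

## 4. Near-ties are rare

**Lemma 4.1.** Fix $k$. Let $d\le N^{3/4}$ be polynomially large, and put $\tau=d^{6/5}$ and $g=d^{1/30}$. Fix $p=(x,0)$ with $|x|\le N$, and $q$ at a time in $[2N,3N]$, with chord slope $|u|\le3$. Fix times $t_1,\dots,t_k\in[0,N]$ that are more than $\tau$ apart.

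The probability that there are $g$-optimal paths $\pi_0\le\dots\le\pi_k$ from $p$ to $q$ with $\pi_j(t_j)-\pi_{j-1}(t_j)>d$ for every $j$ is at most $C_kg^{-k}$.

*Proof.* A *cell* in row $j$ is a set
$$\{(x,t):\ t_j\le t<t_j+\tau,\ |x-ut-y|\le d/4\},\qquad y\in(d/8)\mathbb Z,$$
that meets $\mathcal B$. A path $\pi$ is *central* in this cell if $|\pi(t)-ut-y|\le d/8$ throughout the row.

By Lemma 2.3, w.o.p. every $\sqrt\tau$-optimal path from $p$ to $q$ deviates from a line of slope $u$ by at most $\Lambda d^{9/10}$ within each row. Such a path is central in some cell of each row, and meets at most $C$ cells of that row.

For a tuple of cells $c=(c_1,\dots,c_k)$, one from each row, let $\omega_j$ be $\omega$ with the points in $c_{j+1},\dots,c_k$ deleted. Let $f_j$ be the least action from $p$ to $q$ in $\omega_j$. Thus $f_0\ge\dots\ge f_k$. Define two events.

- $\mathrm{Crit}_c$: $f_0-f_k\le g$, and for each $j$ some path that is $g$-optimal in $\omega_j$ is central in $c_j$.
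- $\mathrm{Ess}_c$: $f_0>f_1>\dots>f_k\ge f_0-\sqrt\tau$.

Given paths as in the statement, choose $c_j$ in which $\pi_j$ is central. Then $\pi_i$ misses $c_j$ for $i<j$, so $\mathrm{Crit}_c$ holds. It therefore suffices to bound $\sum_c\mathbb P(\mathrm{Crit}_c)$.

On $\mathrm{Ess}_c$, every geodesic of $\omega_j$ meets $c_j$ and is $\sqrt\tau$-optimal in $\omega$. So w.o.p. there are at most $C$ choices for $c_k$, then at most $C$ choices for $c_{k-1}$, and so on. There are polynomially many tuples, and hence
$$\sum_c\mathbb P(\mathrm{Ess}_c)\le C^k+1.\tag{4.1}$$

We now fix $c$ and compare the two events. Let $\omega^\lambda$ have intensity $1+\lambda_j/\tau$ in $c_j$ and intensity $1$ elsewhere, where $0\le\lambda_j\le d^{1/11}$. Couple these processes monotonically. The value $f_j(\lambda)$ depends only on $\lambda_1,\dots,\lambda_j$.

A cell has area $d\tau/2$, and $(\lambda_j/\tau)\sqrt{d\tau}\le d^{-1/110}$. Thus the likelihood ratio of $\omega^\lambda$ with respect to $\omega$ lies in $[1/2,2]$ w.o.p. under either law.

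Suppose that we raise $\lambda_j$ by $y\ge g$. We claim that w.o.p.:

**(a)** each $f_i$ decreases by at most $\Lambda y$;

**(b)** if, before the change, some $g$-optimal path of $\omega^\lambda_j$ is central in $c_j$, then $f_j$ decreases by at least $y/\Lambda-g$.

For (a), condition on the larger configuration. Its geodesic collects at most $\Lambda\tau$ points in $c_j$, by Lemma 2.2 applied between its first and last visits. Each of these points is new with probability at most $y/\tau$, independently. Now apply a binomial tail bound.

For (b), condition on the smaller configuration. Straighten the given path between its collected points and the two boundary times of the row. It remains central and $g$-optimal, and it collects at most $\Lambda\tau$ points in the row. Cut the row into intervals of equal length $h$, of order $1/\Lambda$, so that at least half of them contain no collected point.

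In such an interval, a new point in the middle third within distance $\sqrt h/3$ of the path can be collected at kinetic cost at most $1/3$. These opportunities occur independently, each with probability at least a constant times $h^{3/2}y/\tau$. A binomial tail bound proves (b).

Fix $\Lambda$ as in (a) and (b). Put
$$y=3\Lambda g,\qquad\Gamma=\{y,2y,\dots,\lfloor g\rfloor y\}^k,\qquad\lambda_j^*=\Lambda^{3j}gy .$$
All these parameters are below $d^{1/11}$ for large $N$.

W.o.p., $\mathrm{Crit}_c$ holds for at most one $\lambda\in\Gamma$. Indeed, suppose that it holds for $\lambda$ and $\lambda'$, and that these first differ at $j$, with $\lambda_j<\lambda'_j$. Then (b) gives
$$f_j(\lambda')\le f_j(\lambda)-2g\le f_{j-1}(\lambda')-2g,$$
which contradicts $\mathrm{Crit}_c$ at $\lambda'$.

Also, w.o.p., if $\mathrm{Crit}_c$ holds for some $\lambda\in\Gamma$, then (a), (b) and monotonicity give
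$$f_0-g-\Lambda\sum_{i\le j}\lambda_i^*\ \le\ f_j(\lambda^*)\ \le\ f_0+g-\frac{\lambda_j^*}{2\Lambda}\qquad(1\le j\le k).$$
These inequalities imply $\mathrm{Ess}_c$ at $\lambda^*$.

Sum over $\Gamma$ and use the likelihood ratio bound twice. Up to a negligible error,
$$\lfloor g\rfloor^k\,\mathbb P(\mathrm{Crit}_c)\le4\,\mathbb P(\mathrm{Ess}_c).$$
Summing over $c$ and using (4.1) completes the proof. ∎

Return to the parameters $s,b,d,M,s_0$ of Section 3, and put $g=d^{1/30}$. Let $p=(i,0)$ with $i\in\mathbb Z$, $|i|\le N$. Let $q\in\omega$ have time in $[2N,3N]$, with chord slope at most $3$ in absolute value.

A *chain of length $K$* from $p$ to $q$ consists of:

- a monotone (increasing or decreasing) sequence of $g$-optimal paths $\pi_0,\dots,\pi_K$ from $p$ to $q$;
- times $0\le t_0<\dots<t_K\le N$ with gaps at least $4s_0$.

We require that $\pi_{j-1}$ and $\pi_j$ are disjoint on $(t_{j-1},t_j)$. On that interval, one of them must follow a ray of $\mathcal R$, and the other must consist of at most two pieces of such rays.

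**Lemma 4.2.** For every $a$ there is $K$ such that the probability that any chain of length $K$ exists is $O(N^{-a})$.

*Proof.* Put $m=\lceil d^{1/100}\rceil$, and choose the least $E$ with $m^E\ge N$. The integer $E$ is bounded. Subdivide $(0,m^E]$ repeatedly into $m$ equal half-open intervals, down to length one. Fix $k$, and take $K>k^E$.

Given a chain, each unit interval contains at most one $t_j$. So some interval of the subdivision has at least $k+1$ children that each contain one of $t_1,\dots,t_K$. The right endpoints of the first $k$ of these children lie in $k$ distinct intervals $[t_{j-1},t_j)$. Denote the indices by $j_1<\dots<j_k$.

For each such endpoint $e$, at least two of the four windows $(e+is_0,e+(i+1)s_0)$, $-2\le i\le1$, lie in $(t_{j-1},t_j)$. In one of these two windows, both $\pi_{j-1}$ and $\pi_j$ follow single rays. By Lemma 3.3, they are more than $d$ apart at one of $4(M+1)$ times determined by $e$.

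The $k$ resulting times are at least $b>d^{6/5}$ apart. So $\pi_0,\pi_{j_1},\dots,\pi_{j_k}$ realize the event of Lemma 4.1 or its mirror image. Take a union bound over $p$, over $q$ (by the Mecke formula), over the subdivided interval, and over the times. Up to a negligible term, the probability is at most
$$N^C(\Lambda m)^k\,C_k\,d^{-k/30},$$
with $C$ absolute. This is $O(N^{-a})$ for large $k$. ∎

## 5. Counting merging points

In this section, intervals lie on the line $t=0$ and have integer endpoints. Slopes lie in $\mathbb Q\cap[0,1]$. Put $c_0=1/2000$.

**Proposition 5.1.** Let $r\le N^{1/2}$ be polynomially large. W.o.p., the interval $[0,r]$ has at most $r^{1-c_0}$ distinct merging points with time at most $N$.

*Proof.* Apply Section 3 with $n=\lfloor r^{1/3}\rfloor$. Then $r^{1/25}\le s\le r$ and $g\ge r^{1/1500}$.

Let $p$ be the point of $R_v$ at time $r$. Lemma 2.3 and (2.3) give
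$$\Delta(v)\le A(o,p)-A(o',p)\le Cr,$$
and similarly $\Delta(v)\ge-Cr$. Since $\Delta$ is monotone, the slopes split into at most $C(\sqrt r+r/g)$ intervals of length at most $s^{-1/2}$ on which $\Delta$ varies by at most $g$.

Fix $a$, take $K$ from Lemma 4.2, and put $K'=(K+2)^2$. Assume that there is no chain of length $K$ and that the w.o.p. events above hold. We show that each of these slope intervals yields at most $\Lambda^{2K'+1}$ merging points up to time $N$. Since $a$ is arbitrary, this proves the proposition.

Suppose otherwise. Choose one slope for each merging point, and call this set $F_0$. By Lemma 2.1,
$$L_v<R_{v'}\ \text{ at all times, for all }v<v'\text{ in }F_0.\tag{5.1}$$
In particular, the rays $L_v$, $v\in F_0$, have all split from each other by time $N$.

**Extracting a spine.** Given $F_m$, let $t$ be the last time at which all $L_v$, $v\in F_m$, agree. Group these rays by their position at time $t+4s_0$. By (M) and Corollary 3.4, there are at most $\Lambda$ groups. Let $F_{m+1}$ be the largest group, and mark a ray of $F_m$ that splits from this group exactly at time $t$. The marked slope lies either below all slopes in $F_{m+1}$ or above all of them.

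Perform $2K'$ steps. Keep $K'$ marked rays from the same side, together with one ray $L_*$ of the final group. After relabelling, we have rays $L_1,\dots,L_{K'}$, where $L_j$ leaves $L_*$ at time $t_j\le N$, and $t_{j+1}-t_j\ge4s_0$. Write $v_j,v_*$ for their slopes, and $R_j=R_{v_j}$.

In each case below we construct a chain. Its paths are $g$-optimal by Lemma 2.1. They coincide after time $N$, and we end them at a common Poisson point with time in $[2N,3N]$.

**Case 1: $v_1>\dots>v_{K'}>v_*$.** By (5.1), $R_{K'}>L_*$ at all times. On $(t_j,t_{j+1})$,
$$\min(L_j,R_{K'})>L_*=\min(L_{j+1},R_{K'}).$$
So the paths $\min(L_j,R_{K'})$ and times $t_j$, for $1\le j\le K+1$, form a chain.

**Case 2: $v_1<\dots<v_{K'}<v_*$.** Let $\rho_i$ be the first time at which $R_i$ meets $L_*$. By (5.1), $R_i$ avoids $L_{i-1}$, so $\rho_i>t_{i-1}$.

Suppose first that $\rho_i\ge t_{i+K}$ for some $i\le K'-K$. Before time $t_{i+K}$, we have $\min(L_j,R_i)=L_j$. So the paths $\min(L_j,R_i)$ and times $t_j$, for $i\le j\le i+K$, form a chain.

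Otherwise, $t_{i-1}<\rho_i<t_{i+K}$ for $2\le i\le K'-K$. Put $i_j=2+j(K+2)$ for $0\le j\le K$. The times $\rho_{i_j}$ increase with gaps at least $4s_0$. On $(\rho_{i_{j-1}},\rho_{i_j})$,
$$\max(R_{i_{j-1}},L_*)=L_*<R_{i_j}=\max(R_{i_j},L_*).$$
So the paths $\max(R_{i_j},L_*)$ and times $\rho_{i_j}$ form a chain.

Each case contradicts the absence of chains. ∎

**Proposition 5.2.** There is an absolute $C_1$ such that the following holds with probability $1-O(r^{-a})$, for every $a$. For every slope $v$, any family of non-overlapping subintervals of $[0,r]$ whose $v$-merging times exceed $r^{50}$ has at most $\log^{C_1}r$ members.

*Proof.* Take $N=r^{64}$ and $n=r^{16}$. Then $\sqrt s\ge r$ and $6s_0\le r^{50}$. The rays from the left endpoints of the subintervals are pairwise disjoint up to time $r^{50}$. Apply Corollary 3.4 with $t=0$. ∎

**Proof of Theorem 3.** Put $B=4/c_0$, $r_j=2^{B^j}$, $T_j=r_j^{50}$ and $k_j=\log^{C_1}r_j$. Call an interval of length $r_j$ *good* if it satisfies the conclusion of Proposition 5.2 and has at most $r_j^{1-c_0}$ merging points up to time $T_{j+1}$. By the two propositions, it is bad with probability $O(r_j^{-a})$ for every $a$.

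Let $I_0=[0,2]\subset I_1\subset\cdots$ be random intervals of lengths $r_j$, independent of $\omega$. Choose them so that $I_j$ is uniformly placed among the $r_{j+1}/r_j$ equal subintervals (*children*) of $I_{j+1}$, independently for different $j$.

Restrict the slopes to a finite set $V$ for now. If $I_m$ is good for all $m>j$, let $D_j$ be the number of merging points of $I_j$ later than $T_{j+1}$. Otherwise let $D_j=0$. Put $G_j=\mathbb ED_j/r_j$.

The point $z_v(I_{j+1})$ determines $z_v(I')$ for every child $I'$. Indeed, the rays from the endpoints of $I'$ pass through that point, and geodesics to it are unique. If $I_{j+1}$ is good, each of its merging points therefore accounts for at most $k_{j+1}$ merging points of children later than $T_{j+1}$. Averaging over the position of $I_j$ and using translation invariance gives
$$G_j\le k_{j+1}\big(r_{j+1}^{-c_0}+G_{j+1}\big).$$

We have $G_m\le|V|/r_m$ and $k_1\cdots k_m=e^{O(m^2)}$. Hence the remainder vanishes under iteration, and
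$$G_j\le\sum_{m>j}k_{j+1}\cdots k_m\,r_m^{-c_0}\le Cr_{j+1}^{-c_0/2}=Cr_j^{-2}.$$
The constant does not depend on $V$. By monotone convergence, $\mathbb ED_j\le C/r_j$ when all rational slopes in $[0,1]$ are allowed.

Let $J$ be the least $j$ such that $I_m$ is good for all $m\ge j$. Then $\mathbb P(J>j)=O(r_j^{-a})$ for every $a$, so $\mathbb Er_J<\infty$. The merging points of $I_J$ determine those of $[0,1]$, so
$$\mathbb E|\mathcal Z([0,1])|\le\mathbb E(r_J+D_J)\le\mathbb Er_J+\sum_j\mathbb ED_j<\infty .$$
A merging time of $[0,1]$ exceeds $T_{j+1}$ with probability at most $\mathbb ED_j+\mathbb P(J>j)\le C/r_j$. Since $T_{j+2}$ is a fixed power of $r_j$, the polynomial tail follows. ∎

## 6. Proofs of Theorems 1 and 2

Rays now run backward. The reflection $(x,t)\mapsto(-x,-t)$ preserves slopes and the law of $\omega$, so the preceding results apply.

Every solution satisfies $U(q)\le U(p)+A(p,q)$. Call a path *calibrated* for $U$ if its action on each subinterval equals the increment of $U$. By (I1), a global solution has a calibrated ray from every point.

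For rational $v$, let $U_v$ be the solution constructed in [BCK, Section 7], with $U_v(0,0)=0$. It has mean velocity $v$, and all rays of slope $v$ are calibrated for it. After the reflection, $\Delta_I(v)$ is the increment of $U_v$ across $I$.

We use the standard crossing inequality. Let $x<x'$. Suppose that a $U$-calibrated path ending at $(x,t)$ meets a $U'$-calibrated path ending at $(x',t)$, at a point $p$. Then
$$U(x',t)-U(x,t)\le A(p,(x',t))-A(p,(x,t))\le U'(x',t)-U'(x,t).\tag{6.1}$$
Two such rays must meet if the first has the smaller slope. In particular, the spatial increments of $U_v$ increase with $v$.

### 6.1. The exceptional set

The function $\Delta_I$ is additive over adjacent intervals. By Theorem 3, Lemma 2.1 and shear invariance, $v\mapsto z_v(I)$ is a step function on $\mathbb Q$ for every horizontal lattice interval $I$. Its set of jump locations $\mathcal J(I)\subset\mathbb R$ is locally finite, and it is also the jump set of $\Delta_I$.

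The intensity measure of $\mathcal J(I)$ is locally finite and invariant under rational shifts. It is therefore a multiple of Lebesgue measure, and
$$\mathbb E|\mathcal J(I)\cap[v',v'']|\le C|I|(v''-v').\tag{6.2}$$

Define $\Xi=\bigcup_I\mathcal J(I)$. This set is countable, and $\mathbb P(v\in\Xi)=0$ for each $v$ by (6.2). For rational $v'<v''$, the solutions $U_{v'}$ and $U_{v''}$ have different increments across some $I$, because their mean velocities differ. Thus $\Xi$ meets $[v',v'']$, and so it is dense.

### 6.2. Construction and the jump condition

Let $Q$ be a compact rectangle containing the origin, and fix a bounded range of slopes. Almost surely there is a lattice interval $I$ above $Q$ such that, for all rational slopes in this range, the rays from its endpoints pass strictly to the left and right of $Q$. Indeed, only two extreme slopes need checking, and by translation invariance a long centered interval works with probability tending to one. The merging points of $I$ then lie below $Q$.

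Suppose that $v'<v''$ are rationals in this range with $z_{v'}(I)=z_{v''}(I)=z$. The $v''$-ray from the left end of $I$ and the $v'$-ray from the right end both pass through $z$. By (M), we obtain the following.

**(F)** Every geodesic that starts strictly between these two rays, earlier than $z$, and ends in $Q$ passes through $z$. In particular, so does every ray from $Q$ with slope in $(v',v'')$.

Consequently, for rational $v\in(v',v'')$,
$$U_v(p)=A(z,p)-A(z,(0,0))\qquad(p\in Q).\tag{6.3}$$

For real $v$, define $U_{v+}$ and $U_{v-}$ as the limits along rationals from the right and from the left. By (6.3), these limits are eventually attained on every compact set, and part 1 of Theorem 1 holds.

The inequality $U(q)\le U(p)+A(p,q)$ passes to the limit, as does calibration of the geodesics from $z$ to points of $Q$. Since $Q$ is arbitrary, $U_{v\pm}$ satisfy the evolution equation. Their increments lie between those of rational solutions with slopes on either side of $v$. So they are global solutions with mean velocity $v$.

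### 6.3. Uniqueness and non-uniqueness

Let $U$ be any global solution with mean velocity $v$. Let $\bar v\in[-\infty,\infty]$ be the slope of one of its calibrated rays. If $v'>\bar v$ is rational, apply (6.1) with $U'=U_{v'}$ and let $x'\to+\infty$. This gives $v\le v'$. Together with the symmetric argument, it shows that $\bar v=v$.

If $v\notin\Xi$, we can choose $v'<v<v''$ in (F). Then $U-A(z,\cdot)$ is constant on $Q$, which proves uniqueness. Letting $Q$ grow, we also see that any two rays of slope $v$ meet at arbitrarily early times. By (M), they coalesce.

If $v\in\Xi$, then $U_{v-}$ and $U_{v+}$ have different increments across some $I$, so their velocity fields differ. Their calibrated rays have slope $v$. If all these rays coalesced, $U_{v+}-U_{v-}$ would be constant. This proves part 3.

### 6.4. Attraction

By (2.3) and the Borel–Cantelli lemma, almost surely
$$\bar A((y,-T),p)=o(T+|y|)\qquad(T\to\infty),$$
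uniformly in $y\in\mathbb R$ and $p\in Q$.

Let $W\in\mathbb B_v$, with $v\ge0$ by symmetry. Then $W(y)\ge\phi(y)-o(|y|)-O(1)$ and $W(-vT)=\phi(-vT)+o(T)$ for the following function $\phi$. If $v=0$, take $\phi=0$. If $v>0$, take $\phi(y)=vy$ for $y\le0$ and $\phi(y)=-\tilde vy$ for $y>0$, with a suitable $\tilde v\in[0,v)$.

The function $\phi(y)+y^2/2T$ is minimized at $y=-vT$. It exceeds its minimum by at least $c_\varepsilon(T+|y|)$ when $|y+vT|\ge\varepsilon T$. Hence the minimizers for $\Phi^{-T,t}W(x)$ start at $-vT+o(T)$, uniformly in $(x,t)\in Q$.

If $v\notin\Xi$, then for large $T$ all these minimizers pass through the point $z$ of (F). Thus $\Phi^{-T,t}W(x)-A(z,(x,t))$ is constant on $Q$. By (6.3), this completes the proof of Theorem 1. ∎

### 6.5. Proof of Theorem 2

The upper bound in part 1 follows from (6.2) and monotonicity of $u_v$ in $v$. Let $P(\varepsilon)$ be the probability in question. It does not depend on $v$, by shear invariance. We have $P(1)>0$, because the mean velocities differ. Monotonicity and a union bound give $P(1)\le\lceil1/\varepsilon\rceil P(\varepsilon)$, which is the lower bound.

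For part 2, we may assume that $T$ is large and that $r\le T^{1/4}$ is an integer. Apply (2.3) for all integers $N\ge T$. Outside an event of probability $O(T^{-1})$,
$$|\bar A((y,-T),(x,0))|\le\sqrt T\,\log^C(T+|y|)\qquad(y\in\mathbb R,\ |x|\le r).$$
Complete the square in $vy+(x-y)^2/2T$. This shows that, for every admissible $W$, all minimizers ending in $[-r,r]$ start within $T^{3/4}\log^CT$ of $-vT$.

Put $\varepsilon=T^{-1/4}\log^{C_0}T$, with $C_0$ large. Choose rationals $v'\in[v-2\varepsilon,v-\varepsilon]$ and $v''\in[v+\varepsilon,v+2\varepsilon]$. Apply Lemma 2.3, after a shear, to the rays with these slopes from $(\pm(r+1),0)$. By ordering, outside an event of probability $O(T^{-1})$, all $v'$-rays and $v''$-rays from $[-r,r]\times\{0\}$ are within $T^{3/4}\log^CT$ of $-v'T$ and $-v''T$, respectively, at time $-T$.

The crossings required in (6.1) therefore occur, and
$$u_{v'}(\cdot,0)\le\partial_x\Phi^{-T,0}W\le u_{v''}(\cdot,0)\quad\text{a.e. on }[-r,r].$$
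The function $u_v(\cdot,0)$ satisfies the same bounds. By (6.2), the two bounds coincide with probability at least $1-Cr\varepsilon$. ∎
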